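\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Simply connected links]
{Simply connected links of threefold singularities -- on a problem of Koll\'ar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar asked which manifolds are links of isolated complex singularities.
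We answer the question for simply connected $5$-manifolds, spin or not: such a
manifold is a link if and only if its integral Stiefel--Whitney class $W_3$ vanishes.

More precisely, every almost contact structure on a closed simply connected
$5$-manifold comes from a normal isolated singularity. If the second Betti number
is positive, the manifold is also the link of a rational singularity.
\end{abstract}
\maketitle

\section{Introduction}

The following problem is the theme of Koll\'ar's survey \cite{Ko3}
(see Problem 1 and Paragraph 63 there).

\begin{problem}\label{prob}
Which manifolds are links of isolated complex singularities?
\end{problem}

For $3$-manifolds the answer is classical \cite{Gr, Ne}. In dimension $5$ every
finitely presented group is the fundamental group of a link \cite{KK}, so the natural
next case is that of simply connected $5$-manifolds. We settle this case.

\begin{theorem}\label{main}
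For a closed simply connected smooth $5$-manifold $M$, the following are equivalent.
\begin{itemize}
\item[(1)] $M$ is diffeomorphic to the link of a normal isolated threefold singularity.
\item[(2)] $W_3(M)=0$, that is, $w_2(M)$ has an integral lift.
\end{itemize}
If $b_2(M)\ge 1$, they are also equivalent to
\begin{itemize}
\item[(3)] $M$ is diffeomorphic to the link of an isolated rational threefold singularity.
\end{itemize}
\end{theorem}

The complex tangencies of a link form a contact structure. Let $\varphi$ be an almost
contact structure on an oriented $5$-manifold $M$, that is, a reduction of its structure
group to $U(2)$. We say that a singularity \emph{realizes} $(M,\varphi)$ if some
orientation preserving diffeomorphism from its link to $M$ carries the contact structure
into the homotopy class of $\varphi$. Theorem \ref{main} follows from a sharper statement.

\begin{theorem}\label{main2}
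Let $M$ be a closed oriented simply connected $5$-manifold.
\begin{itemize}
\item[(1)] Every almost contact structure on $M$ is realized by a normal isolated singularity.
\item[(2)] If $b_2(M)\ge 2$, every almost contact structure with $c_1\ne 0$ is realized
by an isolated rational singularity.
\item[(3)] If $b_2(M)=1$, all but finitely many homotopy classes of almost contact
structures are realized by isolated rational singularities.
\end{itemize}
\end{theorem}

Geiges \cite{Ge1} proved that every almost contact structure on such a manifold is
homotopic to a contact structure; see also \cite{vK}. Part (1) says that this contact
structure can be chosen Milnor fillable in the sense of \cite{CNP}. The constructions of
\cite{Ge1, vK} use contact connected sums, and do not produce singularities.

Earlier work on Problem \ref{prob} for these manifolds mostly concerns weighted
homogeneous singularities \cite{BG, Ko1, Ko2}; for compound Du Val points see \cite{IK}.
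Weighted homogeneous links are much more restricted. They carry fixed point free circle
actions, so for each prime $\ell$ at most $b_2+1$ different orders occur among the cyclic
$\ell$-primary summands of $H_2$ (\cite{Ko2} Theorem 3). In the log terminal case the
torsion of $H_2$ is even confined to a short list \cite{Ko1}. By Theorem \ref{main},
neither restriction extends to rational singularities.

We use two constructions. The first places any finite set of suitable singularities on a
rational curve and contracts the curve. This serves as a connected sum which raises $b_2$
by one. The second is an explicit $\C^*$-quotient of a hypersurface $y^2=x^3+G(u,z,w)$,
which lets us prescribe $c_1$ exactly. The plan of building an exceptional set first and
contracting it afterwards is that of \cite{Gr, KK}. The $\C^*$-quotients are of the kind
familiar from flips \cite{Th}. Our homology computation uses the decomposition of the
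exterior of an algebraic link into Seifert pieces, as in \cite{EN}.

From now on a \emph{singularity} is a normal isolated germ of a complex analytic
threefold. Homology and cohomology have integer coefficients unless others are shown.

\section{Preliminaries}

Let $(X,x)$ be a singularity with link $L$ and contact structure $\xi$. Since
$\xi\oplus\C\cong T_X|_L$, the class $c_1(\xi)$ is the restriction of
$-K_{X\setminus\{x\}}$. If $L$ is simply connected, we regard it as a homomorphism
$H_2(L)\to\Z$.

\begin{definition}
Let $k,d\ge 0$ be integers and $A$ a finite abelian group. A closed almost contact
$5$-manifold $M$ has \emph{type} $(k,A,d)$ if
$$\pi_1(M)=\{1\},\qquad H_2(M)\cong\Z^k\oplus A\oplus A,\qquad c_1(H_2(M))=d\Z .$$
The type of a singularity is that of its link. Note that $k=0$ forces $d=0$.
\end{definition}

We recall two results on closed oriented simply connected $5$-manifolds. The first
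extends Smale's classification \cite{Sm} of the spin ones.

\begin{theorem}[Barden \cite{Ba}, see Theorem 2.2 there]\label{barden}
The linking form $b$ on the torsion of $H_2(M)$ is nonsingular and skew-symmetric, and
$b(\alpha,\alpha)=0$ if and only if $w_2(\alpha)=0$. An isomorphism $H_2(M)\to H_2(M')$
preserving $b$ and $w_2$ is induced by an orientation preserving diffeomorphism.
\end{theorem}

\begin{proposition}[\cite{Ge2} Proposition 8.1.1]\label{geiges}
$M$ has an almost contact structure if and only if $W_3(M)=0$. The class $c_1$ gives a
bijection between homotopy classes of almost contact structures and integral lifts
of $w_2(M)$.
\end{proposition}

\begin{corollary}\label{type}
Every closed simply connected almost contact $5$-manifold $(M,\varphi)$ has a type, and
any singularity of that type realizes $(M,\varphi)$.
\end{corollary}

\begin{proof}
As $w_2\equiv c_1 \bmod 2$, the class $w_2$ vanishes on torsion, so $b$ is alternating.
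A finite abelian group with a nonsingular alternating form is isometric to a hyperbolic
module $A\oplus\mathrm{Hom}(A,\mathbb{Q}/\Z)$. Hence $(M,\varphi)$ has a type, and $b$ is
determined by $A$. Two homomorphisms $\Z^k\to\Z$ with the same image differ by an
automorphism of $\Z^k$. So for two manifolds of the same type there is an isomorphism of
their groups $H_2$ preserving $b$ and $c_1$, and hence $w_2$. Apply Theorem \ref{barden}
and Proposition \ref{geiges}.
\end{proof}

Both constructions end with the contraction of a curve. Let $Z$ be a normal threefold and
$C\subset Z$ a compact irreducible curve homeomorphic to $S^2$. Assume that $Z$ and $C$
are smooth away from points $o_1,\dots,o_r\in C$, where $r\ge0$, and let $L_i$ be the
link of $(Z,o_i)$. Let $N$ be a neighbourhood of $C$ such that $C\subset N$ is a homotopy
equivalence, and put $N^0=N\setminus\{o_1,\dots,o_r\}$.

\begin{lemma}\label{link}
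In this situation the following hold.
\begin{itemize}
\item[(1)] There is an exact sequence
$$0\to\bigoplus H_2(L_i)\to H_2(N^0)\to\Z[C]\to\bigoplus H_1(L_i)\to H_1(N^0).$$
\item[(2)] If $\pi_1(L_1)$ is generated by the circle $C\cap L_1$, and the other $L_i$
are simply connected, then $N^0$ is simply connected.
\item[(3)] Let $\pi:Z\to X$ be a proper map onto a normal space which contracts $C$ to a
point $x$ and is an isomorphism elsewhere. Then $N$ can be chosen arbitrarily small and so
that the link $L$ of $(X,x)$ lies in $N^0$, with $\pi_1(L)\cong\pi_1(N^0)$ and
$H_2(L)\cong H_2(N^0)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) is the sequence of the pair $(N,N^0)$, because $N\simeq S^2$ and
$H_q(N,N^0)=\bigoplus\tilde H_{q-1}(L_i)$.

(2) By van Kampen's theorem $\pi_1(N^0)=\pi_1(N\setminus\{o_1\})$. Since $N$ is simply
connected, this group is normally generated by $C\cap L_1$. That circle is null-homotopic
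in $C\setminus\{o_1\}$.

(3) The preimages of small open conical neighbourhoods of $x$ form a neighbourhood basis
of the subpolyhedron $C$, and the inclusions between them are homotopy equivalences. So any
of them can serve as $N$, and $N\setminus C\simeq L$. The space $N\setminus C$ is the
complement of a closed submanifold of real codimension $4$ in the manifold $N^0$. Removing
such a submanifold changes neither $\pi_1$ nor $H_2$.
\end{proof}

\begin{lemma}\label{contract}
Let $(Z,C)$ be as above with $C\cong\PP^1$, and let $\cI$ be the ideal sheaf of $C$.
Assume that $\cI/\cI^2$ is a quotient of $\cO_C(1)^{\oplus a}$ for some $a$. Then a
contraction $\pi:Z\to X$ as in Lemma \ref{link}(3) exists. If $Z$ has rational
singularities, so has $X$.
\end{lemma}

\begin{proof}
Grauert's criterion (\cite{Gr} \S 3, Satz 8) says that $C$ can be contracted if the zero
section of the linear space associated with $\cI/\cI^2$ has a strongly pseudoconvex
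neighbourhood. This holds because that space is a closed subspace of the total space of
$\cO_C(-1)^{\oplus a}$.

For $n\ge0$ the sheaf $\cI^n/\cI^{n+1}$ on $\PP^1$ is globally generated, so it has no
higher cohomology. The theorem on formal functions gives $R^q\pi_*\cO_Z=0$ for $q>0$.
The last assertion follows by composing $\pi$ with a resolution of $Z$.
\end{proof}

The next lemma lists our building blocks. The links of the $P_m$ are well known
\cite{BG, vK}; we include the short computation.

\begin{lemma}\label{blocks}
The following singularities are rational, and each contains a smooth curve germ through
its singular point.
\begin{itemize}
\item[(1)] For $d\ge0$, the contraction $T_d$ of the zero section of
$\cO_{\PP^1}(-1)\oplus\cO_{\PP^1}(-1-d)$. It has type $(1,0,d)$.
\item[(2)] For a prime power $m$, the hypersurface $P_m$ given by
$$x^3+y^3+z^3+w^m=0\quad(3\nmid m),\qquad x^2+y^4+z^4+w^m=0\quad(3\mid m).$$
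It has type $(0,\Z/m,0)$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The canonical class has degree $d$ on the zero section. Rationality and the type
follow from Lemmas \ref{link} and \ref{contract} with $r=0$. A nonzero section of $\cO(1)$
gives a function on $T_d$ which is a linear coordinate on a general fibre of the summand
$\cO(-1)$. So the image of that fibre is smooth.

(2) The section $w=0$ contains a line. The sum of the reciprocals of the exponents exceeds
$1$, so $P_m$ is rational \cite{Fl}. As $P_m$ is a hypersurface, $c_1=0$ and the link is
simply connected \cite{Mi}.

Let $H$ be the Milnor lattice of the surface $w=0$, with monodromy $h$. Then $h^e=1$, where
$e=3$ or $4$ is prime to $m$, and the invariant sublattice $H^h$ has rank $2$
(\cite{Mi} \S 9). By the Wang sequence and \cite{ST}, the group $H_2$ of the link is the
cokernel of $h\otimes\tau-1$ on $H\otimes\Z[\tau]/(1+\dots+\tau^{m-1})$. This is the
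cokernel of $\psi=1+h+\dots+h^{m-1}$ on $H$. The polynomials $1+\dots+t^{e-1}$ and
$1+\dots+t^{m-1}$ generate the unit ideal of $\Z[t]$, so $\psi$ is invertible on $H/H^h$.
On $H^h$ it is multiplication by $m$. Thus its cokernel is $(\Z/m)^2$.
\end{proof}

\section{Proof of the Main Theorems}

We begin with the substitute for the connected sum.

\begin{proposition}\label{sum}
For $1\le i\le r$, let $(X_i,o_i)$ be a singularity of type $(k_i,A_i,d_i)$ which contains
a smooth curve germ $\gamma_i$ through $o_i$. Then for every sufficiently large integer $D$
there is a singularity of type
$$\Big(1+\sum k_i,\ \bigoplus A_i,\ \gcd(D,d_1,\dots,d_r)\Big).$$
It is rational if all the $X_i$ are rational.
\end{proposition}

\begin{proof}
\emph{Step 1. Placing the $X_i$ on a rational curve.}
Choose a function $s$ on $X_i$ which restricts to a coordinate on $\gamma_i$ centred at
$o_i$. Choose functions $v_1,v_2$ which vanish on $\gamma_i$ and generate its ideal at all
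points of $\gamma_i\setminus\{o_i\}$ near $o_i$. After rescaling $s$, we may assume that
this holds on a neighbourhood of the disc $|s|\le2$ in $\gamma_i$. The map
$$\Phi_i=(s+5i,\ v_1,\ v_2):X_i\to\C\times\C^2,$$
where $i$ is the index, is injective on $\gamma_i$ and is locally biholomorphic along the
annulus $1\le|s|\le2$ of $\gamma_i$. So it is an open embedding near that annulus.

Let $X_i'$ be the part where $|s|<2$ of a thin open neighbourhood of the closed disc, and
put
$$Q=\Big(\PP^1\setminus\bigcup_{i=1}^r\{t:|t-5i|\le1\}\Big)\times\C^2 .$$
Glue $X_i'$ to $Q$ by the restriction of $\Phi_i$ to $\{|s|>1\}$. This set is
$\Phi_i^{-1}(Q)\cap X_i'$, so the graph of the gluing is closed in $X_i'\times Q$ and the
result is Hausdorff. We obtain a normal threefold $Z_0$ containing a curve $C_0\cong\PP^1$.
It has the germs $(X_i,o_i)$ at $r$ points of $C_0$, and it is smooth elsewhere.

Choose $N_0\supset C_0$ as in Lemma \ref{link}. The $L_i$ are simply connected, so
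$$H_2(N_0^0)=\bigoplus H_2(L_i)\oplus\Z\sigma_0$$
for a class $\sigma_0$ mapping to $[C_0]$. Put $\kappa=\langle K_{N_0^0},\sigma_0\rangle$.

\medskip\noindent
\emph{Step 2. Making the curve contractible.}
Write $D=\kappa+e+2a$ with $e\in\{0,1\}$. If $e=1$, blow up a smooth curve germ which
meets $C_0$ at one smooth point of $Z_0$ and is not tangent to it. (Shrink $Z_0$ so that
this germ is closed.) Then blow up $a$ further general points of $C_0$. Call the result
$f:Z\to Z_0$, and let $C\cong C_0$ be the strict transform.

Take local coordinates $(t,v_1,v_2)$ in which the curve is the $t$-axis. Blowing up the
origin replaces the generators $v_1,v_2$ of its ideal by $v_1/t,v_2/t$. So each point
blow-up twists the conormal sheaf by $\cO(1)$. Hence $\cI/\cI^2\cong\mathcal{F}_e(a)$ for
one of two fixed coherent sheaves $\mathcal{F}_0,\mathcal{F}_1$ on $\PP^1$. For large $D$
the sheaf $\mathcal{F}_e(a-1)$ is globally generated. By Lemma \ref{contract}, $C$ contracts
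to a singularity $(X,x)$, which is rational if the $X_i$ are.

\medskip\noindent
\emph{Step 3. The type.}
Choose $N\supset C$ as in Lemma \ref{link}(3), with $f(N)\subset N_0$. The link $L$ of $X$
is simply connected by Lemma \ref{link}(2). By Lemma \ref{link}(1) and the five lemma,
$f_*:H_2(N^0)\to H_2(N_0^0)$ is an isomorphism. Thus
$$H_2(L)=\bigoplus H_2(L_i)\oplus\Z\sigma,\qquad f_*\sigma=\sigma_0 .$$
On $H_2(L_i)$ the homomorphism $c_1$ has image $d_i\Z$. On $N^0$ we have
$$K=f^*K_{N_0^0}+eE_0+2(E_1+\dots+E_a),$$
where the exceptional divisors $E_l$ are Cartier on $N$ and $E_l\cdot C=1$. As $\sigma$
maps to $[C]\in H_2(N)$, we get $\langle K,\sigma\rangle=\kappa+e+2a=D$.
\end{proof}

This construction reaches neither $k=0$, nor $d=0$, nor small $d$ when $k=1$. For these we
use explicit equations.

Fix an integer $p\ge1$, pairs $(m_i,q_i)$ of coprime positive integers $(1\le i\le r)$, and
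distinct complex numbers $a_i$ with $|a_i|<1$. Put $n=\sum m_i$ and assume that
\begin{equation}\label{cong}
n\ge4,\qquad n+6=pj\quad\text{for an integer } j\equiv1 \pmod 6 .
\end{equation}
Define
$$g(z,w)=\prod_{i=1}^r\big((w-a_iz)^{m_i}+z^{m_i+pq_i}\big),\qquad
Y=\{y^2=x^3+g(z,w)\}\subset\C^4 .$$
The factors of $g$ are reduced and have different tangent lines. So $g$ is reduced at the
origin, and $(Y,0)$ is an isolated singularity. All monomials of $g$ have degree
$\equiv-6 \pmod p$, so $\mu_p$ acts on $Y$ by
$$\epsilon\cdot(x,y,z,w)=(\epsilon^2x,\ \epsilon^3y,\ \epsilon^{-1}z,\ \epsilon^{-1}w).$$
A point fixed by some $\epsilon\ne1$ lies on the cuspidal curve $\{(\tau^2,\tau^3,0,0)\}$,
on which $\epsilon$ acts by $\tau\mapsto\epsilon\tau$. Hence the action is free away from
the origin. Let $V=Y/\mu_p$, and let $L_V$ be its link at the origin.

Let $\zeta=\exp(2\pi\sqrt{-1}/6)$ and $\Lambda=\Z[\zeta]$. We shall use repeatedly that
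$\zeta-1=\zeta^2$ is a unit of $\Lambda$.

\begin{proposition}\label{V}
The group $\pi_1(L_V)$ is cyclic of order $p$, and is generated by the link of the curve
$\{z=w=0\}\subset V$. Moreover
$$H_2(L_V)\cong\bigoplus_{i=1}^r\Lambda/\nu_i\Lambda,\qquad
\nu_i=\sum_{l=0}^{m_i-1}\zeta^{(q_i+1)l}.$$
\end{proposition}

\begin{proof}
The link of $Y$ is simply connected \cite{Mi}, so $\pi_1(L_V)=\mu_p$. The link of the curve
lifts to a path from $\tau$ to $\exp(2\pi\sqrt{-1}/p)\tau$, so it is a generator. We now
compute $H_2$.

\medskip\noindent
\emph{Step 1. A fibration by cubic curves.}
For small $\eta$, the sets $\{0<\max(|x|,|z|,|w|)<\eta\}\subset V$ form a basis of
punctured neighbourhoods of the origin. By semialgebraic triviality, the inclusions between
them are homotopy equivalences. So each has the homotopy type of $L_V$. Removing the curve
$z=w=0$, which has real codimension $4$, does not change $H_2$. Thus $H_2(L_V)=H_2(U)$,
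where
$$U=\{|x|<\eta,\ 0<\max(|z|,|w|)<\eta\}\subset V .$$
Consider the projection
$$\phi:U\to B=\{(z,w):0<\max(|z|,|w|)<\eta\}/\mu_p .$$
Since $n\ge4$, we may assume that $|g|<\eta^3/2$ on $B$. Let $\Delta\subset B$ be the
smooth curve $g=0$, and let $\iota:B\setminus\Delta\to B$ be the inclusion.

The fibres of $\phi$ are the curves $F_t=\{y^2=x^3+t,\ |x|<\eta\}$ with $t=g(z,w)$. Over
$B\setminus\Delta$ they form a locally trivial bundle of once-punctured tori. Let $\cV$ be
the local system of their first cohomology groups. Near a point of $\Delta$, a branch of
$g$ is a local coordinate. The union of the $F_t$ over a small disc $|t|<t_0$ is contracted
to a point by $(x,y)\mapsto(\lambda^2x,\lambda^3y)$, $0\le\lambda\le1$. Therefore
$$\phi_*\Z=\Z,\qquad R^1\phi_*\Z=\iota_!\cV,\qquad R^q\phi_*\Z=0\quad(q\ge2).$$

For $t\neq0$, a sixth root $\theta$ of $t$ gives a homotopy equivalence
$(x,y)\mapsto(x/\theta^2,y/\theta^3)$ from $F_t$ to the affine curve $y^2=x^3+1$. The action
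of $\mu_6$ on this curve makes its $H^1$ a free $\Lambda$-module of rank one. Lift a loop in
$B\setminus\Delta$ to a path from $(z,w)$ to $(\lambda z,\lambda w)$, where $\lambda^p=1$,
and continue a sixth root $\theta$ of $g$ along it. As
$g(\lambda z,\lambda w)=\lambda^{-6}g(z,w)$, the formula
\begin{equation}\label{chi}
\chi=\lambda\cdot\theta(\text{end})/\theta(\text{start})
\end{equation}
defines a character $\chi:\pi_1(B\setminus\Delta)\to\mu_6$. In $V$, the point $(x,y)$ over
the start is identified with $(\lambda^{-2}x,\lambda^{-3}y)$ over the end. So the two
trivializations differ by the action of $\chi^{\pm1}$. After conjugating the
$\Lambda$-structure if necessary, $\cV$ is the rank one local system of $\Lambda$-modules
with monodromy $\chi$.

\medskip\noindent
\emph{Step 2. The Leray sequence.}
On a meridian of $\Delta$ we have $\chi=\zeta$. Since $\zeta-1$ is a unit, $\cV$ has no
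cohomology on a meridian, and $\iota_!\cV=R\iota_*\cV$. Write
$H^q(\cV)=H^q(B\setminus\Delta,\cV)$. The space $B$ has the homotopy type of a lens space,
so the Leray spectral sequence gives an exact sequence
$$H^2(B)\to H^2(U)\to H^1(\cV)\to H^3(B)\xrightarrow{\phi^*}H^3(U)\to H^2(\cV)\to0,$$
with $H^2(B)$ finite and $H^3(B)=\Z$.

The smooth surfaces $\{x=0\}$ and $\{y=0\}$ in $U$ are proper over $B$, of degrees $2$ and
$3$. Restricting to them and pushing forward gives two maps $H^3(U)\to H^3(B)$, whose
compositions with $\phi^*$ are $2$ and $3$. So $\phi^*$ is split injective. By the universal
coefficient theorem,
\begin{equation}\label{uct}
\operatorname{rank}H_2(U)=\operatorname{rank}_\Z H^1(\cV),\qquad
\operatorname{Tors}H_2(U)\cong\operatorname{Tors}H^2(\cV).
\end{equation}

\medskip\noindent
\emph{Step 3. Decomposition of the base.}
Fix $\delta>0$ such that the closed discs of radius $\delta$ about the $a_i$ are disjoint
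and lie in the open unit disc. Take $\eta'>0$ very small, and put
$$\Sigma=\{\max(|z|,|w|)=\eta'\}/\mu_p,\qquad\Gamma=\Sigma\cap\Delta .$$
By the local conic structure, $B\setminus\Delta\simeq\Sigma\setminus\Gamma$. Let
$S_i\subset\Sigma$ be the solid torus $|w/z-a_i|\le\delta$, with coordinates
$\ell=w/z-a_i$ and $v=z^p$. On $S_i$,
$$g=z^n(\ell^{m_i}+v^{q_i})\,g_i,$$
where $g_i$ is close to a nowhere vanishing function of $\ell$ alone. The link $\Gamma$ is
the union of the torus knots $\ell^{m_i}+v^{q_i}=0$, which lie in the interiors of the $S_i$.

The closure $\Sigma_0$ of $\Sigma\setminus\bigcup S_i$ is a circle bundle over a planar
surface. Its fibres are the loops $t\mapsto\exp(2\pi\sqrt{-1}\,t/p)(z,w)$, $0\le t\le1$. On
$\Sigma_0$ the ratio of $g$ to its initial form, which has degree $n$, is close to $1$. By
\eqref{chi} and \eqref{cong}, the value of $\chi$ on a fibre is
$$\exp\Big(2\pi\sqrt{-1}\,\Big(\frac1p+\frac n{6p}\Big)\Big)=\zeta^j=\zeta .$$
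So $\cV$ has no cohomology on the fibres. Hence it has none on $\Sigma_0$ or on its boundary
tori, and the Mayer--Vietoris sequence gives
\begin{equation}\label{mv}
H^q(\cV)=\bigoplus_{i=1}^rH^q(S_i\setminus\Gamma,\cV).
\end{equation}
On the core $c_i=\{\ell=0\}$ of $S_i$ we have $g=z^{n+pq_i}g_i$. The same computation gives
$\chi(c_i)=\zeta^{j+q_i}=\zeta^{q_i+1}$.

\medskip\noindent
\emph{Step 4. One solid torus.}
We drop the index $i$. The circle action $(\ell,v)\mapsto(\lambda^q\ell,\lambda^mv)$ makes
$S\setminus\Gamma$ a Seifert fibration over a once-punctured disc. All fibres other than $c$
are regular, and they are homotopic to $c^m$. The base retracts onto a loop around the
puncture, joined by an arc to the image of $c$. So $S\setminus\Gamma$ is homotopy equivalent
to the $2$-complex of the presentation
$$\langle c,s\mid sc^ms^{-1}c^{-m}\rangle .$$
Put $\alpha=\chi(c)-1$ and $\beta=\chi(s)-1$. We have $\nu=1+\chi(c)+\dots+\chi(c)^{m-1}$.
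By Fox calculus the cochain complex with coefficients in $\cV$ is
$$\Lambda\longrightarrow\Lambda^2\longrightarrow\Lambda,\qquad
1\mapsto(\alpha,\beta),\qquad(u_1,u_2)\mapsto\nu(\beta u_1-\alpha u_2).$$
The group generated by $\chi(c)$ and $\chi(s)$ contains the value $\zeta$ of a meridian. So
the ideal $(\alpha,\beta)$ contains the unit $\zeta-1$, and the complex would be exact
without the factor $\nu$. Therefore
$$H^1(S\setminus\Gamma,\cV)\cong\ker(\nu:\Lambda\to\Lambda),\qquad
H^2(S\setminus\Gamma,\cV)\cong\Lambda/\nu\Lambda .$$
By \eqref{uct} and \eqref{mv}, an index with $\nu_i=0$ contributes $\Z^2\cong\Lambda$ to
$H_2(U)$, and any other index contributes the finite group $\Lambda/\nu_i\Lambda$.
\end{proof}

We need only the three kinds of pairs listed in Table \ref{pairs}.

\begin{table}[h]
\begin{center}
\begin{tabular}{|l||c|c|c|}
\hline
$(m_i,q_i)$&$\zeta^{q_i+1}$&$\nu_i$&$\Lambda/\nu_i\Lambda$\\ \hline
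$(m,6m-1)$&$1$&$m$&$(\Z/m)^2$\\ \hline
$(3,1)$&$\zeta^2$&$0$&$\Z^2$\\ \hline
$(1,5)$&$1$&$1$&$0$\\ \hline
\end{tabular}
\end{center}
\caption{}\label{pairs}
\end{table}

\begin{corollary}\label{choice}
Given $p\ge1$, $e\ge0$ and a finite abelian group $A$, the pairs $(m_i,q_i)$ can be chosen
so that \eqref{cong} holds and $H_2(L_V)\cong\Z^{2e}\oplus A\oplus A$.
\end{corollary}

\begin{proof}
Write $A$ as a sum of cyclic groups. Take one pair of the first kind for each summand, and
$e$ pairs of the second kind. A pair of the third kind raises $n$ by one and contributes
nothing to $H_2$. Add such pairs until $n\ge4$ and $n+6\equiv p\pmod{6p}$.
\end{proof}

Next we complete the curve $z=w=0$ in $V$ to a compact curve and contract it. Put
$$G(u,z,w)=u^j\prod_{i=1}^r\big((w-a_iz)^{m_i}+u^{q_i}z^{m_i+pq_i}\big),\qquad
\hat Y=\{y^2=x^3+G\}\subset\C^5 .$$
Let $\C^*$ act on $(x,y,u,z,w)$ with weights $(2,3,p,-1,-1)$. By \eqref{cong}, $G$ has
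weight $pj-n=6$, so $\hat Y$ is invariant. Let $X$ be the spectrum of the ring of invariant
functions on $\hat Y$, and let $x_0\in X$ be the image of the origin.

\begin{proposition}\label{X}
If $H_2(L_V)\cong\Z^{2e}\oplus A\oplus A$, then $(X,x_0)$ is a normal isolated singularity
of type $(2e+1,A,|p-3|)$.
\end{proposition}

\begin{proof}
The singular locus of the hypersurface $\hat Y$ lies in $\{x=y=G=0\}$, which has codimension
$2$ in $\hat Y$. So $\hat Y$ is normal. Hence so are $X$ and
$$Z=\big(\hat Y\setminus\{x=y=u=0\}\big)/\C^*
=\operatorname{Proj}\bigoplus_{l\ge0}\cO(\hat Y)_l .$$
The natural map $\pi:Z\to X$ is projective. A point of $\hat Y$ maps to $x_0$ exactly when
$x=y=u=0$ or $z=w=0$. All other points have closed orbits and finite stabilizers. So $\pi$
is an isomorphism over $X\setminus\{x_0\}$, and
$$C=\pi^{-1}(x_0)=\{z=w=0\}=\{y^2=x^3\}\subset\PP(2,3,p).$$

The open set $u\ne0$ of $Z$ is $V$. The curve $C\cap V$ is parametrized bijectively by
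$\tau^p\in\C$, and both $C$ and $V$ are smooth at its points other than the origin $o$.
There is one more point of $C$, namely $(1,1,0,0,0)$. Near it the function $y/x$ has weight
$1$, so $y=x$ is a slice for the action. The equation becomes $x^2=x^3+G$, with $x$ near $1$.
Thus $Z$ is smooth there with coordinates $(u,z,w)$, and $C$ is the $u$-axis.

We conclude that $C$ is homeomorphic to $S^2$, and that a neighbourhood of $C$ in $Z$ is
smooth away from $o$. In particular $x_0$ is an isolated singularity. Also the divisor
$H=\{u=0\}$ is Cartier near $C$, and $H\cdot C=1$.

By Proposition \ref{V} and Lemma \ref{link}, the link $L$ of $X$ is simply connected, and
there is an exact sequence
$$0\to H_2(L_V)\to H_2(L)\to\Z[C]\to\Z/p\to0 .$$
Hence $H_2(L)=H_2(L_V)\oplus\Z\sigma$, where $\sigma$ maps to $p[C]$.

It remains to find $c_1$. The residue form $dx\wedge du\wedge dz\wedge dw/y$ generates the
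canonical bundle of the smooth locus of $\hat Y$, and it has weight $p-3$. Over $N^0$ the
quotient map is a principal $\C^*$-bundle. Contracting the form with the vector field of
the action gives a generator $\omega$ of the pull-back of $K_{N^0}$, again of weight $p-3$.
The invariant section $u^{3-p}\omega^{\otimes p}$ descends to $N^0$, so
$$pK_{N^0}\sim(3-p)H .$$
As $H$ is Cartier on all of $N$, its class vanishes on $H_2(L_V)$ and takes the value $p$ on
$\sigma$. So $c_1=-K$ vanishes on $H_2(L_V)$, and $c_1(\sigma)=p-3$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{main2}.}
By Corollary \ref{type}, it suffices to construct a singularity of each type $(k,A,d)$, and
a rational one in the stated cases. Write $A=\bigoplus\Z/m_i$ with each $m_i$ a prime power.

\medskip\noindent
Case 1. $k\ge2$ and $d\ge1$.

\smallskip\noindent
Apply Proposition \ref{sum} to the $P_{m_i}$, one copy of $T_d$ and $k-2$ copies of $T_0$,
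with $D$ a large multiple of $d$. By Lemma \ref{blocks} we get a rational singularity of type
$(k,A,d)$. This proves (2).

\medskip\noindent
Case 2. $k=1$ and $d$ is sufficiently large in terms of $A$.

\smallskip\noindent
Apply Proposition \ref{sum} to the $P_{m_i}$ with $D=d$; if $A=0$, take $T_d$. We get a
rational singularity of type $(1,A,d)$. By Proposition \ref{geiges}, each value of $d$
belongs to at most two homotopy classes on $M$. This proves (3).

\medskip\noindent
Case 3. $k=2e+1$ is odd and $d\ge0$ is arbitrary.

\smallskip\noindent
Apply Corollary \ref{choice} and Proposition \ref{X} with $p=d+3$.

\medskip\noindent
Case 4. $k=2e$ is even and $d=0$.

\smallskip\noindent
Apply Corollary \ref{choice} with $p=1$. Then $V=Y$ is a hypersurface, so its link is simply
connected and $c_1=0$.

\medskip
Since $k=0$ forces $d=0$, Cases 1, 3 and 4 cover all types. This proves (1). \qed

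\medskip\noindent
{\bf Proof of Theorem \ref{main}.}
On a link, $c_1$ is an integral lift of $w_2$. So (1) implies (2), and clearly (3) implies
(1). Assume (2), and orient $M$. By Proposition \ref{geiges}, $M$ has an almost contact
structure, and Theorem \ref{main2}(1) gives (1). If $b_2(M)\ge1$, then $w_2(M)$ has
infinitely many integral lifts, and Theorem \ref{main2}(2) or (3) gives (3). \qed

\section{Examples and Further Remarks}

\begin{example}
Let $M$ be the simply connected non-spin $5$-manifold with $W_3=0$ and
$H_2(M)=\Z\oplus(\Z/2)^2\oplus(\Z/4)^2$. By \cite{Ko2} Theorem 3, $M$ has no fixed point
free circle action. So it is not the link of a weighted homogeneous singularity.

Take $p=2$ and the pairs $(2,11)$, $(4,23)$, $(1,5)$, $(1,5)$. Then $n=8$ and $j=7$. With
$w_i=w-a_iz$, the hypersurface $\hat Y$ is
$$y^2=x^3+u^7(w_1^2+u^{11}z^{24})(w_2^4+u^{23}z^{50})(w_3+u^5z^{11})(w_4+u^5z^{11}).$$
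Its quotient by $\C^*$, acting with weights $(2,3,2,-1,-1)$, has link $M$, and $c_1$
generates $H^2(M)$. A rational singularity with link $M$ is obtained from Proposition
\ref{sum}, applied to $P_2$ and $P_4$ with $D$ large and odd.
\end{example}

Links of normal surface singularities are irreducible $3$-manifolds \cite{Ne}. In dimension
$5$ the situation is different, since the condition $W_3=0$ is preserved by connected sums.

\begin{corollary}
The connected sum of two simply connected links of isolated threefold singularities is
diffeomorphic to the link of an isolated threefold singularity.
\end{corollary}

\begin{remark}
The hypotheses $b_2\ge1$ and $c_1\ne0$ in the statements on rational singularities mark a
change in the nature of the problem. A rational threefold singularity $(X,x)$ is
Cohen--Macaulay, so $H^1(X\setminus\{x\},\cO)=0$ for a Stein representative. If $c_1=0$,
which is automatic for a simply connected link with $b_2=0$, the exponential sequence shows
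that $K_X$ is trivial. Then $X$ is Gorenstein and canonical. We do not determine the links
of such singularities. Nor do we decide whether the finitely many classes left out of
Theorem \ref{main2}(3) come from rational singularities.
\end{remark}

\end{document}
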